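\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}

\title[Four-dimensional RCD spaces]{Manifold recognition and orbifold structure for non-collapsed four-dimensional RCD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-collapsed $\RCD(K,4)$ space without boundary is a topological manifold if and only if the cross-sections of its tangent cones are $3$-spheres and its second rational homology is locally finite-dimensional. Under the same homological assumption, an orientable space is an orbifold with isolated singularities, provided that cone points over the Poincar\'e sphere do not accumulate. Both conclusions apply to non-collapsed limits of orientable $4$-manifolds with a lower Ricci bound and bounded second Betti number. We also show that two Gromov--Hausdorff close orientable $\RCD(K,4)$ manifolds are homeomorphic exactly when their second Betti numbers agree.
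\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the local topology of non-collapsed $\RCD(K,4)$ spaces without boundary. By the three-dimensional results of Bru\`e--Pigati--Semola \cite{BPS24} and Deng--Pigati \cite{DP25}, the cross-sections of the tangent cones at a point $x$ of such a space $X$ share one homeomorphism type. We call it the \emph{link} of $x$. It is a spherical $3$-manifold or the suspension of $\mathbb{RP}^2$.

We say that $X$ has \emph{locally finite second homology} if every point has a neighborhood $V$ such that $H_2(V;\Q)\to H_2(X;\Q)$ has finite rank. This holds, for instance, if $b_2(X)<\infty$ or if $X$ is locally contractible. Our main result is the following.

\begin{Thm}\label{main} (Manifold recognition theorem).
Let $(X,\dd,\HH^4)$ be a non-collapsed $\RCD(K,4)$ space without boundary. Then $X$ is a topological manifold if and only if all its links are homeomorphic to $\Sp^3$ and it has locally finite second homology.
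\end{Thm}

In dimension three the tangent cones alone decide the question \cite[Theorem 1.8]{BPS24}, and they determine the local topology at every point \cite[Theorem 1.1]{DP25}. The same is true for Alexandrov spaces of any dimension \cite{P93}. Under Ricci bounds the theory has stopped at dimension three because of Menguy's example \cite{M00}, a four-dimensional non-collapsed Ricci limit which is not a manifold although all its tangent cones are homeomorphic to $\R^4$. Theorem~\ref{main} says that accumulation of two-dimensional homology is the only way in which this can happen. To our knowledge, manifold structure in dimension four under a lower Ricci bound alone was known only near almost regular points \cite{CC97,KM21} and for spaces that split off a line \cite{BPS24}.

Our second result allows other links.

\begin{Thm}\label{orb} (Orbifold structure theorem).
Let $(X,\dd,\HH^4)$ be a non-collapsed $\RCD(K,4)$ space without boundary, with locally finite second homology, all of whose links are manifolds. Let $\PP$ be the set of points whose link is not $\Sp^3$, and let $\PP_I\subseteq\PP$ be the set of those whose link is the Poincar\'e homology sphere. If $\PP_I$ is locally finite, then $X$ is a topological orbifold, and:
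\begin{enumerate}
\item $\PP$ is locally finite;
\item $X\setminus\PP$ is a topological manifold;
\item every $x\in\PP$ has a neighborhood homeomorphic to the tangent cones at $x$.
\end{enumerate}
Without the assumption on $\PP_I$, the same holds in the open set $X\setminus\overline{\PP_I}$.
\end{Thm}

The links are manifolds if $X$ is orientable \cite{BBP24} or a Ricci limit \cite[Theorem 1.1]{BPS24}. The set $\PP_I$ is empty if the volume density exceeds $1/120$ everywhere.

Theorem~\ref{orb} leaves two cases open. We do not treat singular lines of the form $\R\times C(\mathbb{RP}^2)$. We also do not know whether $\PP_I$ is automatically locally finite, since our argument detects a singular point through the first homology of its link. A related question for smooth manifolds was recently settled by An and Yoon \cite{AY26}, who showed that a contractible complete $4$-manifold with $\Ric\ge0$ and Euclidean volume growth is homeomorphic to $\R^4$.

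For limits of smooth manifolds, the homological assumption can be placed on the sequence.

\begin{Cor}\label{limits} (Ricci limits).
Let $X$ be a non-collapsed pointed limit of complete orientable $4$-manifolds $M_i$ with $\Ric\ge-3$ and $\sup_i b_2(M_i)<\infty$. Then the conclusions of Theorem~\ref{orb} hold for $X$. In particular, $X$ is a topological manifold if and only if all its links are $3$-spheres.
\end{Cor}

When $\PP_I$ is locally finite, this gives the regularity away from codimension four conjectured by Cheeger and Colding \cite[Conjecture 0.7]{CC97}. Finally, we obtain a four-dimensional version of the stability theorems of \cite{BPS24,DP25}.

\begin{Thm}\label{stab} (Topological stability theorem).
Consider compact non-collapsed $\RCD(-3,4)$ spaces without boundary which are orientable topological manifolds. For every such $X$ there is $\eps>0$ such that every such $X'$ with $d_{GH}(X,X')<\eps$ satisfies $b_2(X')\ge b_2(X)$. Equality holds if and only if $X'$ is homeomorphic to $X$.
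\end{Thm}

Strict inequality does occur, by Perelman's examples \cite{P97}.

\subsection{Outline of the proof}
Suppose that all links are spheres and that the set $S$ of non-manifold points is not empty. As in \cite{BPS24}, Baire's theorem lets us assume that $X$ is almost conical at all small scales around all points of $S$. At each scale, $S$ then lies close to the set of vertices of a cone, which is a point, a line or a plane.

The first task is to control the manifold $X\setminus S$. Our main lemma uses harmonic sections of flat bundles to push loops off sets of small capacity. It implies that small loops near a spherical point are contractible. (A similar conclusion for smooth manifolds near cones splitting a line was obtained by Huang and Huang \cite[Lemma 3.2]{HH25} from the slicing theory of \cite{BPS24}.) Poincar\'e duality then shows that the intersection form is the only obstruction to local contractibility. The homological assumption removes this obstruction.

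An iteration going back to Perelman \cite{P94} carries contractibility across $S$. Hence $X$ is locally a homology manifold, and by Quinn's theorem it is the image of a $4$-manifold $N$ under a cell-like map $\pi$.

The main difficulty is to shrink the fibers of $\pi$. The disjoint disks theorem is not available in dimension four. The shrinking theorem of Bestvina, Daverman, Venema and Walsh \cite{BDVW01} covers singular sets of dimension zero and those contained in one-dimensional ANRs. Our set $S$ may be two-dimensional, and it may alternate between looking like a plane and looking like a line as the scale decreases.

We instead move any given surface in $N$ off all large fibers. The surface is first arranged to cross the vertex planes in finitely many parallel sheets. Their number is uncontrolled, so they cannot be separated at one scale. We remove them one at a time, passing to a smaller scale after each. A theorem of Edwards on cell-like maps with thin fibers then shows that $X$ is a manifold.

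The main lemma remains valid after finitely many points are deleted. Together with the linking form, this shows that an orbifold point near a spherical point creates a non-zero intersection number, unless its link is a homology sphere. Theorem~\ref{orb} then follows by the nearest point argument of \cite{DP25}.

\section{Preliminaries}

A \emph{space} means a non-collapsed $\RCD(-3,4)$ space without boundary. This is no restriction, by scaling. Convergence of spaces is pointed, non-collapsed, and realized in a proper metric space $Z$. Limits are again spaces, and the measures $\HH^4$ converge \cite{DPG18,BNS22}. Manifolds are topological and have no boundary.

\subsection{Cones and links}
Let $\YY_v$ be the compact family of non-collapsed $\RCD(2,3)$ spaces $Y$ without boundary with $\HH^3(Y)\ge v$. The tangent cones at the points of a bounded subset of a space have the form $C(Y)$ with $Y\in\YY_v$, for a single $v>0$ \cite{DPG18}. We write $o$ for the vertex, and we use the following facts.

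\begin{itemize}
\item[(R1)] There is $\eps_0>0$ such that, if $X$ is $\RCD(-\eps_0r^{-2},4)$ and $\HH^4(B_r(x))\ge(1-\eps_0)\omega_4r^4$, then an open set homeomorphic to $\R^4$ lies between $B_{\eps_0r}(x)$ and $B_r(x)$ \cite{CC97,KM21}. Regular points are dense.
\item[(R2)] Each $Y\in\YY_v$ is a spherical manifold or the suspension of $\mathbb{RP}^2$. If $Y_j\to Y$ in $\YY_v$, then the approximations can eventually be taken to be homeomorphisms \cite[Corollary 1.2, Theorem 1.3]{DP25}.
\item[(R3)] If $Y$ is a manifold, its tangent cones have cross-section $\Sp^2$ \cite[Theorem 1.8]{BPS24}. Hence all points of $C(Y)\setminus\{o\}$ have link $\Sp^3$. By \cite[Theorem 1.10]{BPS24} and the cone structure, there is $C_0(v)\ge1$ such that every ball $B_r(z)\subset C(Y)$ is contractible in $B_{C_0r}(z)$.
\item[(R4)] The set of vertices of $C(Y)$, called its \emph{spine}, is the factor $\R^k\times\{o\}$ of a splitting $C(Y)=\R^k\times C(Y')$; see \cite{ABS19}. If $k\ge3$, the cone is $\R^4$. We write points as $(t,w)$, and $|w|$ is the distance to $\R^k\times\{o\}$.
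\item[(R5)] Two points outside a finite set $P$ are joined by paths of almost minimal length avoiding $P$ \cite[Lemma 2.2]{BBP24}. In particular, balls remain connected when $P$ is removed.
\end{itemize}

Fix a distance inducing pointed Gromov--Hausdorff convergence. A ball $B_r(x)$ is \emph{$\delta$-conical} if $(X,r^{-1}\dd,x)$ is at distance at most $\delta$ from $(C(Y),o)$ for some $Y\in\YY_v$. At any given point, all small balls are $\delta$-conical.

If $B_s(x)$ is $\delta$-conical for all $s\le r$ and $\delta$ is small, then the cross-sections at comparable scales are close. By (R2) they are all homeomorphic, so the link is well defined. We call $x$ \emph{spherical} if its link is $\Sp^3$.

The set of $x$ such that $B_s(x)$ is $\delta$-conical for all $s\le1/m$ is closed. Baire's theorem therefore gives the following.

\begin{Lem}\label{baire}
Let $S\ne\emptyset$ be relatively closed in a bounded open set, and let $\delta>0$. There are $p\in S$ and $r>0$ such that $B_s(x)$ is $\delta$-conical for all $x\in S\cap B_r(p)$ and $s\le r$.
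\end{Lem}

\subsection{Intersection numbers}
An open subset of $X$ is \emph{essential} if it is an orientable manifold whose intersection form on $H_2(\,\cdot\,;\Q)$ is not zero. An open set is \emph{null} if it contains no essential set. It is \emph{locally null} if each of its points has a null neighborhood.

\begin{Lem}\label{null}
If an open set $V\subseteq X$ contains $m$ disjoint essential sets, then $H_2(V;\Q)\to H_2(X;\Q)$ has rank at least $m$. If $V$ contains no infinite family of disjoint essential sets, then it is locally null. In particular, a space with locally finite second homology is locally null.
\end{Lem}

\begin{proof}
Let $\alpha\cdot\beta\neq0$ in an essential set $W$. The Poincar\'e dual of $\beta$ has compact support, so it extends by zero to a class in $H^2(X;\Q)$. This class is non-zero on $\alpha$ and vanishes on cycles disjoint from $W$. The first claim follows.

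A Euclidean neighborhood of a manifold point is null. Every essential set contains a relatively compact essential subset, whose closure contains only manifold points. So if every neighborhood of a non-manifold point contains an essential set, we can choose infinitely many disjoint ones.
\end{proof}

\subsection{Connectivity along a sequence}
Let $X_i\to X$, and let $p_i:N_i\to X_i$ be continuous maps whose images are dense in $X_i$ near the points under consideration. In our applications $p_i$ is an inclusion or a cell-like map.

\begin{Def}
The sequence $(N_i)$ is \emph{$k$-connected at $x\in X$} if for every $\rho>0$ there is $\sigma>0$ such that, for large $i$ and all $l\le k$, every map $\Sp^l\to p_i^{-1}(B_\sigma(x))$ is null-homotopic in $p_i^{-1}(B_\rho(x))$. Here the balls are taken in $Z$.
\end{Def}

\begin{Lem}\label{transfer}
Let $(N_i)$ be $(k-1)$-connected at every point of a compact set $A\subseteq X$. For every $\eps>0$ there is $\sigma>0$ such that the following holds for large $i$. Let $\Pi$ be a finite polyhedron of dimension at most $k$, and let $f$ map $\Pi$ to the $\sigma$-neighborhood of $A$ in $Z$. Then every map $g$ from a subpolyhedron to $N_i$ with $\dd(f,p_ig)<\sigma$ extends to $\Pi$ with $\dd(f,p_ig)<\eps$.
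\end{Lem}

\begin{proof}
A finite covering makes the choices in the definition uniform over $A$. Triangulate $\Pi$ finely and extend $g$ over successive skeleta, as in \cite{Pet90}.
\end{proof}

\begin{Lem}\label{blowup}
Suppose that $N_i\subseteq X_i$, that $(N_i)$ is not $k$-connected at $x$, and that $C$ is a tangent cone at $x$. Then a subsequence, rescaled by factors tending to infinity, converges to $C$ and is not $k$-connected at $o$.
\end{Lem}

\begin{proof}
Let the condition fail for $\rho$, and let $(X,r_j^{-1}\dd,x)\to C$. Choose $i_j$ so that the condition fails for $\sigma=r_j/j$ and $i=i_j$, and so large that $(X_{i_j},r_j^{-1}\dd)\to C$.
\end{proof}

\subsection{Tools from geometric topology}
A \emph{resolution} is a proper cell-like map from a manifold onto a Euclidean neighborhood retract (ENR). A map $f:N\to U$ is a \emph{$\delta$-equivalence over $V\subseteq U$} if it has a homotopy inverse over $V$, with homotopies whose tracks have diameter less than $\delta$ when measured in $U$.

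\begin{itemize}
\item[(T1)] \emph{The $\alpha$-approximation theorem, in local form.} Let $U$ be a metrized $n$-manifold with $n\ge4$. Let $V$ be a relatively compact neighborhood of a compact set $A\subseteq U$, and let $\eps>0$. There is $\delta>0$ such that, whenever a map $f$ from an $n$-manifold $N$ to $U$ is proper and a $\delta$-equivalence over $V$, there is an embedding $\varphi$ of a neighborhood of $A$ into $N$ with $\dd(f\varphi,\mathrm{id})<\eps$ \cite{CF79,FW91}.
\item[(T2)] \emph{Local contractibility.} Let $V$ be a neighborhood of a compact set $A$ in a manifold. An embedding of $V$ sufficiently close to the inclusion agrees on $A$ with a homeomorphism that is close to the identity and supported in $V$ \cite{EK71}.
\item[(T3)] \emph{Transversality.} Let $F$ be a closed locally flat surface in a $4$-manifold. Let $L\times\R^{4-k}$ be a product neighborhood of a submanifold $L$ of dimension $k\le2$, and let $A\subseteq L$ be compact. After an arbitrarily small ambient isotopy of $F$, we have $F\cap(A\times D)=T\times D$ for a small disk $D$ and a finite set $T$, which is empty if $k\le1$ \cite[Theorem 9.5A]{FQ90}.
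\item[(T4)] \emph{Resolutions.} A connected ENR homology $4$-manifold containing a manifold point has a resolution \cite{Q82,Q87}. A resolution can be changed into a homeomorphism over an open manifold subset of the target, without changing the other fibers \cite[\S2.6]{Q82}. Resolutions are homotopy equivalences over all open sets, and proper uniform limits of resolutions are resolutions \cite[\S17]{D86}.
\item[(T5)] \emph{Edwards' shrinking theorem.} Let $\pi:N\to O$ be a resolution, with $N$ open in $\R^4$. Suppose that the fibers which are not points avoid the $2$-skeleton of the cubical lattice $2^{-m}\Z^4$ for every $m$. Then $O$ is a manifold.
\end{itemize}

Statement (T5) is the case $n=4$ of the theorem that a cell-like map of an $n$-manifold onto an ENR is a near-homeomorphism if its non-degeneracy set has embedding dimension at most $n-3$ \cite[\S\S22--23]{D86}. Unlike the disjoint disks theorem, this does not require $n\ge5$.

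The local form (T1) is what the handle induction of \cite{CF79} proves for $n\ge5$. We recall the passage to $n=4$. Apply the case $n=5$ to $f\times\mathrm{id}_{\Sp^1}$ over a larger compact set, and lift to an embedding $\tilde\varphi$ into $N\times\R$. The region between $N\times\{0\}$ and $\tilde\varphi(\,\cdot\,,1)$ is a finely controlled, locally $1$-connected $h$-cobordism over a neighborhood of $A$. By \cite[Theorem 2.1.1]{Q82} it has a controlled product structure over $A$, and this gives $\varphi$.

\begin{Pro}\label{embed}
Let $X_i\to X$, and let $U\subseteq X$ be an open set which is a manifold. Suppose that, over a neighborhood of each compact subset of $U$ and for large $i$, the space $N_i$ is a $4$-manifold and $p_i$ is proper. Suppose also that $(N_i)$ is $4$-connected at every point of $U$.

Then, for every compact $A\subseteq U$ and large $i$, there are embeddings $\varphi_i$ of a fixed neighborhood of $A$ into $N_i$ with $\sup\dd(p_i\varphi_i,\mathrm{id})\to0$. Their images contain the preimage of a fixed neighborhood of $A$ in $Z$.
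\end{Pro}

\begin{proof}
Since $U$ is an ANR, there is a retraction $R$ of a neighborhood of $U$ in $Z$ onto $U$. By Lemma~\ref{transfer} and the argument of \cite{Pet90}, the maps $R\circ p_i$ are $\delta_i$-equivalences over any relatively compact subset of $U$, with $\delta_i\to0$. Apply (T1) to a compact neighborhood $A'$ of $A$.

By $0$-connectivity, a point of $N_i$ projecting near $A$ is joined to $\varphi_i(A')$ by a path with small projection. The frontier of $\varphi_i(A')$ projects near the frontier of $A'$, so the path stays in $\varphi_i(A')$.
\end{proof}

\section{Main lemma}

In this section we control the topology of a manifold region that is close to a spherical point. The analytic input is that loops can be pushed off sets of small capacity, even after finitely many points have been deleted.

\begin{Lem}\label{mainlemma} (Main lemma).
For $v,s\in(0,1)$ there is $\eps>0$ with the following property. Let $X$ be a space and $y\in X$, with $\HH^4(B_1(y))\ge v$ and $B_{20}(y)\ne X$. Let $P$ be a finite set such that $\Omega:=B_{10}(y)\setminus P$ is a manifold, and let $a\in B_1(y)\setminus P$. Suppose that a Lipschitz function $\psi:B_{10}(y)\to[0,1]$ satisfies
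\[
\psi=1\ \text{ on }B_s(a),\qquad \int|\nabla\psi|^2\,d\HH^4\le\eps .
\]
Then every loop in $B_1(y)\setminus P$ based at $a$ is homotopic in $\Omega$, relative to $a$, to a loop in $\{\psi>0\}$.
\end{Lem}

\begin{proof}
Let $G=\pi_1(\Omega,a)$, and let $H\le G$ be the image of $\pi_1(\{\psi>0\}\setminus P,a)$. Consider the flat orthogonal bundle over $\Omega$ with fiber $\ell^2(G/H)$. The basis vector $e_H$ extends to a parallel section $\sigma$ over the component of $\{\psi>0\}\setminus P$ containing $a$. Set $\sigma=0$ elsewhere. Then $\psi\sigma$ is a locally Lipschitz section with energy at most $\eps$. Constants $C$ below depend only on $v$ and $s$.

Minimize the energy among sections $\psi\sigma+\xi$, where $\xi$ lies in the $W^{1,2}$-closure of the Lipschitz sections compactly supported in $B_9(y)\setminus P$. The Poincar\'e inequality for $|\xi|\in W^{1,2}_0(B_9(y))$ shows that there is a minimizer $u$, and that
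\begin{equation}\label{energy}
\int|\nabla u|^2+\int|u-\psi\sigma|^2\le C\eps .
\end{equation}
Projecting onto the unit ball of the fibers does not increase the energy, so $|u|\le1$.

In a local flat trivialization, the components $u_k$ of $u$ are harmonic. They are locally Lipschitz \cite{J14}, and the self-improved Bochner inequality \cite{S14} gives $\Delta|\nabla u_k|\ge-3|\nabla u_k|$ weakly. This inequality passes to $\ell^2$-norms by convexity. For infinite sums, we use the mean value and Caccioppoli inequalities \cite{BB11} to bound the partial sums locally in $L^\infty\cap W^{1,2}$. Thus the globally defined function $h:=|\nabla u|$ satisfies
\begin{equation}\label{sub}
\Delta h\ge-3h\quad\text{weakly on }B_9(y)\setminus P .
\end{equation}

We claim that \eqref{sub} holds across each $z\in P\cap B_9(y)$. Write $d=\dd(z,\cdot)$. Caccioppoli's inequality for the bounded section $u$ and the mean value inequality for $h$ give $h\le C/d$ near $z$. Let $\chi_t$ be the logarithmic cut-off which vanishes for $d\le t^2$ and equals $1$ for $d\ge t$. Since $\HH^4(B_r(z))\le Cr^4$, we have
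\[
\int(1+h^2)|\nabla\chi_t|^2\le\frac{C}{|\log t|}\longrightarrow0\qquad\text{as }t\to0 .
\]
Test \eqref{sub} with $\chi_t^2\eta^2h$, where $\eta$ is a fixed cut-off around $z$. This shows that $h\in W^{1,2}$ near $z$. Testing with $\chi_t$ times a non-negative Lipschitz function and letting $t\to0$ proves the claim.

The mean value inequality and \eqref{energy} now give $h\le C\sqrt\eps$ on $B_8(y)$, with a constant independent of $P$. Hence $u$ changes by at most $C\sqrt\eps$ per unit length along paths in $B_8(y)\setminus P$. By (R5) and \eqref{energy}, we get $|u(a)-e_H|\le C\sqrt\eps$. Therefore every loop $\gamma$ in $\Omega$ based at $a$ of length at most $5$ satisfies
\[
|\gamma\cdot e_H-e_H|\le C\sqrt\eps<1,
\]
which means that $\gamma\in H$. By (R5), every loop in $B_1(y)\setminus P$ based at $a$ is homotopic in $\Omega$ to a product of such loops.
\end{proof}

\begin{Pro}\label{pi1}
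Let $X_i\to X$ and let $x\in X$ be spherical. Suppose that there are $\rho_0>0$ and finite sets $P_i$ such that $(X_i\cap B_{\rho_0}(x))\setminus P_i$ is a manifold. Then $(X_i\setminus P_i)$ is $1$-connected at $x$.
\end{Pro}

\begin{proof}
We prove by downward induction on $k$ that the claim holds if some tangent cone at $x$ splits off $\R^k$. For $k\ge3$ it follows from (R1).

Let $k\le2$. By Lemma~\ref{blowup}, we may assume that $X=\R^k\times C(Y')$, that $x=o$, and that $\rho_0$ is as large as we like. By (R3), $Y'$ is homeomorphic to $\Sp^{3-k}$. Points outside $L:=\R^k\times\{o\}$ are spherical and have tangent cones splitting off $\R^{k+1}$, so the sequence is $1$-connected at all of them.

Take $x_i\to o$ and put $B^i_r=B_r(x_i)\setminus P_i$. These sets are connected by (R5). By scale invariance, it suffices to show that loops in $B_1^i$ contract in $B_{12}^i$ for large $i$.

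Fix $a=(0,w_0)$ with $|w_0|=1/10$, and base points $a_i\to a$ outside $P_i$. Let $\psi$ be the logarithmic cut-off of $\dd(\cdot,L)$ which vanishes up to distance $c$ and equals $1$ beyond distance $\sqrt c$. Since $L$ has codimension at least two, volume convergence bounds the energy of $\psi$ on $B_{10}(x_i)$ by $C/|\log c|$ for large $i$. Fix $c$ so small that Lemma~\ref{mainlemma} applies. Then every loop in $B_1^i$ based at $a_i$ is homotopic in $B_{10}^i$ to a loop at distance more than $c$ from $L$.

Such a loop is uniformly close to a loop in the compact set
\[
A=\{(t,w):\ |w|\ge c/2,\ |t|^2+|w|^2\le11^2\},
\]
which is homotopy equivalent to $Y'$. If $k\le1$, then $A$ is simply connected and Lemma~\ref{transfer} completes the proof.

Let $k=2$. Let $m$ be the circle $\{t=0,\ |w|=1/10\}$, and let $m_i$ be loops based at $a_i$ converging to it. By Lemma~\ref{transfer}, the image of $\pi_1(B_1^i)$ in $\pi_1(B_{12}^i)$ is the cyclic group generated by $m_i$. It remains to show that $m_i$ is null-homologous in $B_1^i$. For then it is a product of commutators there, and its image in the cyclic group is trivial.

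The points of $m$ are regular. By (R1) and Proposition~\ref{embed}, a neighborhood of $m$ embeds in $X_i$ by a map $\varphi_i$ close to the identity. Choose a continuous map
\[
f=(f',f''):B_1(x_i)\to\R^2\times[0,\infty)
\]
which approximates $(t,|w|)$ uniformly and equals $(t,|w|)\circ\varphi_i^{-1}$ near $\varphi_i(m)$. Choose $t_0\notin f'(P_i)$ close to $0$.

The fiber $f^{-1}(t_0,1/10)$ is a circle homotopic to $m_i$, and $f$ is a product projection near it. Its Poincar\'e dual in $H^3_c(B_1^i;\Z_2)$ is thus the pull-back of the generator of $H^3(\R^3,\R^3\setminus\{(t_0,1/10)\};\Z_2)$. The segment $\{t_0\}\times[-1,1/10]$ has compact preimage in $B_1^i$, and its other endpoint has empty preimage. The generators at the two endpoints agree modulo the complement of the segment, so the pull-back vanishes.

Hence $m_i$ is null-homologous modulo $2$, and so it preserves orientation. Every loop in $B_1^i$ is homotopic in $B^i_{12}$ to a power of $m_i$, so $B_1^i$ is orientable. The same argument with integer coefficients now shows that $m_i$ is null-homologous.
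\end{proof}

\begin{Pro}\label{tame}
Let $X_i\to X$ and let $x\in X$ be spherical. If $X_i\cap B_{\rho_0}(x)$ is a null manifold for some $\rho_0>0$, then $(X_i)$ is $4$-connected at $x$.
\end{Pro}

\begin{proof}
By Lemma~\ref{blowup}, we may assume that $X=C(Y)$ with $Y\cong\Sp^3$, that $x=o$, and that $\rho_0$ is as large as we like. Write $B_r=B_r(x_i)$, with $x_i\to o$. By Proposition~\ref{pi1}, the sequence is $1$-connected everywhere. For fixed $r$ and large $i$, Lemma~\ref{transfer} gives two facts:
\begin{enumerate}
\item loops in $B_r$ contract in $B_{2r}$, and in particular $B_r$ is orientable;
\item the inclusion $B_{4r}\setminus\bar B_{3r}\subset B_{5r}\setminus\bar B_{2r}$ is zero on $\tilde H_0$ and on $H_1$.
\end{enumerate}

We claim that $H_k(B_r;\Z)\to H_k(B_{5r};\Z)$ is zero for $k=2,3$. Suppose that $\alpha$ has non-zero image, and choose $\xi\in H^k(B_{5r};\Q/\Z)$ with $\xi(\alpha)\ne0$. The obstruction to extending $\xi|_{\bar B_{2r}}$ to a compactly supported class on $B_{5r}$ lies in
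\[
H^{k+1}_c(B_{5r}\setminus\bar B_{2r};\Q/\Z)\cong H_{3-k}(B_{5r}\setminus\bar B_{2r};\Q/\Z).
\]
By naturality, it is the image of the corresponding obstruction for the pair $(B_{4r},\bar B_{3r})$. When $k=3$, the latter is a reduced $0$-dimensional class, since it vanishes in $H_c^4(B_{4r};\Q/\Z)$. By (2), the obstruction is zero in both cases. The Poincar\'e dual of an extension is a class $\beta\in H_{4-k}(B_{5r};\Q/\Z)$ with $\alpha\cdot\beta\ne0$.

If $k=3$, then $\beta$ vanishes in $B_{10r}$ by (1), a contradiction. If $k=2$, the Bockstein of $\beta$ in $H_1(B_{5r};\Z)$ vanishes in $B_{10r}$. So $\beta$ is the reduction of a rational class there, and $B_{10r}$ is essential. This is again a contradiction, and the claim follows.

Also $H_4(B_r;\Z)=0$, because $B_r$ is connected and non-compact. The local Hurewicz theorem \cite[Theorem 0.8.3]{DV09} says that, in a sufficiently long chain of inclusions which are trivial on $H_k$ and on the lower homotopy groups, the composition is trivial on $\pi_k$. Applying it for $k=2,3,4$ completes the proof.
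\end{proof}

\begin{Pro}\label{links}
In the situation of Proposition~\ref{pi1}, suppose that $X_i\cap B_{\rho_0}(x)$ is null. There is $\sigma>0$ such that the following holds for large $i$. If $z\in P_i\cap B_\sigma(x)$ is the vertex of a neighborhood homeomorphic to the cone over a spherical manifold $L$, then $H_1(L;\Z)=0$.
\end{Pro}

\begin{proof}
Apply Proposition~\ref{pi1} twice. We find $\sigma<\rho<\rho_0$ such that $V=(X_i\cap B_\rho(x))\setminus P_i$ is an orientable manifold in which all loops of $V\cap B_\sigma(x)$ contract. Remove a small open cone at $z$. This leaves a deformation retract $V'$ of $V$ with boundary $L$, and $H_1(L)\to H_1(V')$ is zero.

Suppose that $H_1(L)\neq0$. The linking form of $L$ is non-degenerate, so there are cycles $c,c'$ with $\mathrm{lk}(c,c')\ne0$ in $\Q/\Z$. Each of them bounds an integral chain in $V'$ and a rational chain in $L$. The differences are classes in $H_2(V;\Q)$ whose intersection number is $\pm\mathrm{lk}(c,c')$ modulo $\Z$. Hence $V$ is essential, a contradiction.
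\end{proof}

\section{Manifold recognition}

By Lemma~\ref{null}, the sufficiency in Theorem~\ref{main} is a consequence of the following local statement.

\begin{Thm}\label{local}
Let $U$ be a locally null open subset of a space. If all points of $U$ are spherical, then $U$ is a manifold.
\end{Thm}

Suppose that this fails. Restrict to a bounded part of $U$, apply Lemma~\ref{baire} to the set of non-manifold points, and rescale. For a fixed $v>0$ and every $\delta>0$, we obtain an object of the following kind.

\begin{Def}
A \emph{$\delta$-configuration} is a space $X$ satisfying $\RCD(-\delta,4)$, with a point $p$ in its set $S$ of non-manifold points, such that:
\begin{enumerate}
\item $B_{1/\delta}(p)$ is null;
\item $\HH^4(B_r(x))\ge vr^4$ for $x\in B_{1/\delta}(p)$ and $r\le1/\delta$;
\item for $x\in S\cap B_{1/\delta}(p)$ and $r\le1/\delta$, the ball $B_r(x)$ is $\delta$-conical, with cross-section homeomorphic to $\Sp^3$.
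\end{enumerate}
\end{Def}

We will show that $\delta$-configurations do not exist when $\delta$ is small in terms of $v$.

By a \emph{blow-up sequence} we mean a convergent sequence $(X_j,r_j^{-1}\dd,x_j)$, where $X_j$ is a $\delta_j$-configuration, $\delta_j\to0$, $x_j\in S_j$, and both $r_j$ and $\dd(x_j,p_j)$ are bounded. Its limit is a cone $C$ with cross-section $\Sp^3$. By (R1), the volume density of $C$ at $o$ is at most $1-\eps_0$, so its spine has dimension at most two. Passing to a subsequence, $S_j$ converges to a closed set $S_\infty$. Each point of $S_\infty$ is a vertex of $C$, so $S_\infty$ lies in the spine.

\subsection{Resolution and charts}

\begin{Lem}\label{contr}
For every $R$ there is $\delta>0$ such that the following holds in any $\delta$-configuration. For $x\in S\cap B_R(p)$, $r\le R$ and $k\le4$, every map $\Sp^k\to B_r(x)$ is null-homotopic in $B_{50C_0r}(x)$.
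\end{Lem}

\begin{proof}
Write $\rho=\dd(\cdot,S)$. All points and radii below are bounded in terms of $R$ and $C_0$. We will choose $\kappa>0$ small in terms of $C_0$, and then $\delta$ small.

We first claim that
\begin{equation}\label{whitney}
B_s(z)\text{ is contractible in }B_{3C_0s}(z)\quad\text{if }0<\kappa\rho(z)\le s\le\frac{\rho(z)}{10C_0}.
\end{equation}
Otherwise, take counterexamples $z_j$ with $\delta_j\to0$, and blow up at scale $\rho(z_j)$ around a nearest point of $S_j$. Let $z_j\to z\in C$. The open ball $B_1(z)$ misses $S_\infty$, so Propositions~\ref{tame} and~\ref{embed} give almost isometric embeddings of $\bar B_{1/2}(z)$. They transport the contractions of (R3) to $X_j$, a contradiction.

Next we prove the following by induction on $k\le4$. A map $f:\Sp^k\to X$ whose image contains $z$ and has diameter at most $r$ extends to the disk, with values within distance $20C_0\max\{r,\kappa\rho(z)\}$ of $z$. The lemma follows from this. For $k=0$ we use a geodesic. For $k\ge1$ there are two cases.

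If $\rho(z)\ge20C_0r$, then \eqref{whitney} gives an extension within distance $6C_0\max\{r,\kappa\rho(z)\}$ of $z$.

If $\rho(z)<20C_0r$, then a large ball around $z$ is $\eps r$-close to a ball in a cone, where $\eps\to0$ as $\delta\to0$. Using (R3), approximate $f$ by a map into the cone, and extend that map to the disk inside a ball of radius $2C_0r$. Triangulate the disk finely. Keep $f$ on the boundary, and send the interior vertices to corresponding points of $X$. Then extend over the $k$-skeleton by the inductive hypothesis.

Since $\rho\le30C_0r$ in this region, the boundary of each $(k+1)$-simplex is mapped to a set of diameter at most $C(\eps+\kappa)r$, where $C$ depends only on $C_0$. We choose $\kappa\le1/(60C_0)$ and $\eps$ so that this is at most $r/2$. All these sets lie within distance $4C_0r$ of $z$.

Repeat the dichotomy on each $(k+1)$-simplex with $r/2$ in place of $r$, and continue. A simplex filled at stage $m\ge1$ has $\kappa\rho\le2^{-m}r$. Hence everything constructed inside a simplex of stage $m$ stays within distance $20C_02^{-m}r$ of the image of its boundary. The construction therefore converges to a continuous extension with the required bound.
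\end{proof}

By Lemma~\ref{contr} at the points of $S_\infty$, and Proposition~\ref{tame} elsewhere,
\begin{equation}\label{allconn}
\text{every blow-up sequence is $4$-connected at every point of $C$.}
\end{equation}

\begin{Lem}\label{hom}
If $\delta$ is small, then $B_{50}(p)$ is an ENR homology $4$-manifold.
\end{Lem}

\begin{proof}
The ball is locally compact and has dimension at most four. It is locally $4$-connected by Lemma~\ref{contr}, so it is an ENR. Its local homology vanishes above degree four.

Fix $x\in S\cap B_{50}(p)$. In degrees at most four, put $G(t)=H_*(X,X\setminus\bar B_t(x))$ and $A=H_*(\R^4,\R^4\setminus\{0\})$. By \eqref{allconn}, Lemma~\ref{transfer} and compactness, the following holds for small $\delta$ and all $r\le1$. Singular chains can be transferred between $B_{100r}(x)$ and an approximating cone, in both directions, with error less than $r/100$. The cone is homeomorphic to $\R^4$, so we obtain homomorphisms
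\[
A\to G(8r)\to A\to G(4r)\to A\to G(2r)\to A .
\]
Here each composition $A\to A$ is the identity, and each composition $G(t)\to G(t/2)$ is the natural map. Thus the image of $G(8r)\to G(4r)$ is isomorphic to $A$, and it maps isomorphically onto the image of $G(4r)\to G(2r)$. Hence $H_*(X,X\setminus\{x\})=\varinjlim G(t)\cong A$.
\end{proof}

\begin{Def}
Let $\pi:N\to O$ be a resolution of an open set $O\subseteq X$. Let $C=C(Y)$, with $Y\in\YY_v$ homeomorphic to $\Sp^3$ and density at most $1-\eps_0$ at $o$. An embedding $\varphi$ of $B_{10}(o)\subset C$ into $N$ is an \emph{$\eps$-chart of radius $r$} if:
\begin{enumerate}
\item $|\dd(\pi\varphi(a),\pi\varphi(b))-r\,\dd(a,b)|\le\eps r$ for all $a,b$;
\item the image of $\varphi$ contains $\pi^{-1}(B_{9r}(\pi\varphi(o)))$;
\item every $a$ with $\pi\varphi(a)\in S$ is within distance $\eps$ of the spine.
\end{enumerate}
It is a chart \emph{at} $x$ if $\dd(\pi\varphi(o),x)\le\eps r$.
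\end{Def}

Restricting to a ball of radius $10c$ around a point of the spine and rescaling gives an $(\eps/c)$-chart of radius $cr$, if $\eps<c$.

\begin{Lem}\label{charts}
For every $\eps>0$ there is $\delta>0$ such that the following holds in any $\delta$-configuration. If $x\in S\cap B_5(p)$ and $r\le2$, then every resolution of an open set containing $B_{20r}(x)$ has an $\eps$-chart of radius $r$ at $x$.
\end{Lem}

\begin{proof}
Counterexamples would give a blow-up sequence. By \eqref{allconn} and (T4), the resolutions are $4$-connected at every point of $B_{20}(o)\subset C$. Proposition~\ref{embed} gives embeddings satisfying (1) and (2) for large $j$. They satisfy (3) because $S_\infty$ lies in the spine.
\end{proof}

By (T4), $B_{50}(p)$ has a resolution. A chart of radius $2$ at $p$ contains the preimage of $B_{10}(p)$. So, for small $\delta$, there is a resolution
\[
\pi_0:N\to O:=B_{10}(p)\qquad\text{with $N$ open in $\R^4$.}
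\]

\subsection{Moving surfaces off large fibers}
Put $S_0=S\cap\bar B_1(p)$. The next proposition is the heart of the proof.

\begin{Pro}\label{push}
Let $\delta$ be small in terms of $v$. Let $\pi:N\to O$ be any resolution, let $F\subset N$ be a closed locally flat surface, and let $\eta,\tau>0$. There is a homeomorphism $H$ of $N$, supported in $\pi^{-1}(B_3(p))$, such that $\dd(\pi H,\pi)<\tau$ and every fiber of $\pi H$ over $S_0$ which meets $F$ has diameter less than $\eta$.
\end{Pro}

We build $H$ as a composition of compactly supported homeomorphisms, called \emph{moves}. The \emph{size} of a move $G$ is $\sup\dd(\pi G,\pi)$. The map $\pi$ and its charts stay fixed, while each move carries along both the surface $F$ and the metric of $N$. In these terms, the goal is that every fiber of $\pi$ over $S_0$ which meets the final surface has diameter less than $\eta$ in the final metric.

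A cone with two-dimensional spine is the product of $\R^2$ and the cone over a circle of length $\ell$, where $\ell$ ranges in a compact subset of $(0,2\pi)$. Rescaling the angle identifies it with $\R^2\times\R^2$ and preserves $t$ and $|w|$. In such a cone, let
\[
\Box=[-1,1]^2\times\{|w|\le1\}.
\]

\begin{Lem}\label{sheets}
There is $\eps_1(v)>0$ with the following property. Assume that $\eps_1$-charts of all radii at most $1/10$ exist at all points of $S\cap B_3(p)$. Let $\varphi$ be an $\eps_1$-chart of radius $r\le1/10$ with two-dimensional spine and $\pi\varphi(\Box)\subset B_3(p)$. Suppose that
\[
F\cap\varphi(\Box)=\varphi(T\times\{|w|\le1\})
\]
for a finite set $T\subset(-1,1)^2$. Then, for any compatible metric on $N$, there is a move supported in the interior of $\varphi(\Box)$ with the following effect: every fiber over $S$ that meets $F\cap\varphi(\Box)$ lies in the interior of $\varphi(\Box)$ and has diameter less than $\eta$.
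\end{Lem}

\begin{proof}
We argue by induction on the number $m$ of points of $T$. There is nothing to prove for $m=0$. Note that
\begin{equation}\label{far}
\dd(\pi\varphi(t,w),S)\ge(|w|-2\eps_1)r\quad\text{on }\Box .
\end{equation}

Any two $m$-point subsets of the open square are related by a compactly supported isotopy $f_s$. Consider the move $(t,w)\mapsto(f_{\lambda(|w|)}(t),w)$, where $\lambda=1$ on $[0,1/2]$ and $\lambda=0$ near $1$. It \emph{slides} the sheets to any chosen positions in the region $|w|\le1/2$. Their remaining parts miss $\pi^{-1}(S)$, by \eqref{far}.

Suppose first that there is $t_0$ with $|t_0|\le1/2$ such that $\varphi(\Box)\cap\pi^{-1}(S)$ has no point with $|t-t_0|<10^{-4}$. Slide all sheets into that disk. Then $F\cap\varphi(\Box)$ misses $\pi^{-1}(S)$, and we are done.

Otherwise, choose $x=\pi\varphi(t_x,w_x)\in S$ with $|t_x|<10^{-4}$, and an $\eps_1$-chart $\varphi'$ of radius $r/100$ at $x$. In the present case, $S$ contains three points near $x$ which approximately form a right triangle with legs $r/100$. By property (3) of charts, the spine of $\varphi'$ is two-dimensional.

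As $\eps_1\to0$, the map $\varphi^{-1}\varphi'$ becomes uniformly close on $B_5(o)$ to a map
\[
\Lambda(t,w)=\Big(t_x+\frac{At}{100},\ \frac{Bw}{100}\Big),\qquad A,B\in O(2).
\]
Indeed, a limit of such transition maps is a homothety between balls in two cones with two-dimensional spines. It preserves the singular sets, which are the spines, and hence it has this form. By (T2), for small $\eps_1$ there is a move $G$ of size at most $r/1000$, supported in $\varphi\Lambda(B_5(o))$, with $G\varphi\Lambda=\varphi'$ on $\Box$.

Slide one sheet to $t_1=(1/2,0)$, and slide the other $m-1$ sheets into the disk $|t-t_x|<10^{-3}$. Then apply $G$. Now $F\cap\varphi'(\Box)$ consists of $m-1$ parallel sheets in the chart $\varphi'$. Before $G$ was applied, the parts of these sheets outside $\varphi\Lambda(\Box)$ had $|w|>1/100$. By \eqref{far} they still miss $\pi^{-1}(S)$. Apply the inductive hypothesis to $\varphi'$, with the current metric.

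It remains to treat the sheet at $t_1$. The ball $\varphi(B_{1/4}(t_1,0))$ is disjoint from $\varphi'(\Box)$. It meets $F$ only in that sheet, which is a cone with vertex $(t_1,0)$. All fibers over $S$ that meet this sheet lie in $\varphi(B_{1/8}(t_1,0))$.

Choose $s>0$ so that $\varphi(B_s(t_1,0))$ has diameter less than $\eta$. Apply a radial move, supported in the ball of radius $1/4$, which expands the ball of radius $s$ onto the ball of radius $1/8$. It preserves $F$, and in the new metric the fibers in question have diameter less than $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{push}]
Let $r$ be much smaller than $\min\{\tau,1\}$. Take a maximal $r/2$-separated set $\{x_\alpha\}$ in $S_0$, so that the balls $B_r(x_\alpha)$ cover $S_0$. By the Bishop--Gromov inequality, the points $x_\alpha$ fall into a universally bounded number $J$ of classes, each of which is $10r$-separated. Put
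\[
a_j=100^{-j},\qquad b=a_J/10,\qquad c=b/100,\qquad \eps=c\min\{\eps_1,1/100\}/10 .
\]
Choose $\delta$ according to Lemma~\ref{charts}, and fix an $\eps$-chart $\varphi_\alpha$ of radius $r$ at each $x_\alpha$. Note that $\delta$ does not depend on $r$.

\smallskip
\emph{Step 1: separating the intersections.} Consider the shells
\[
\Sigma_\alpha=\{z\in S:\ |\dd(z,x_\alpha)-r|\le br\}.
\]
We will arrange that $\dd(\pi(F),\Sigma_\alpha)\ge2br$ for all $\alpha$.

We treat the classes in the order $j=1,\dots,J$. Let $x_\alpha$ belong to the $j$-th class. If the spine of $\varphi_\alpha$ is a point, then $\Sigma_\alpha$ is empty. Otherwise let $\Gamma$ be the unit sphere of the spine, which is a circle or a pair of points. The distance from $\Gamma$ is
\[
\nu=\big((|t|-1)^2+|w|^2\big)^{1/2}.
\]
By (T3), an arbitrarily small move makes $F$ disjoint from $\varphi_\alpha(\Gamma)$. A radial expansion in the variables $(|t|-1,w)$, supported in $\{\nu\le2a_j\}$, then makes $F$ disjoint from $\{\nu<a_j\}$. These moves have total size at most $3a_jr$.

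On $\pi^{-1}(\Sigma_\alpha)$ we have $\nu\le b+5\eps\le a_j/5$. Hence $\dd(\pi(F),\Sigma_\alpha)\ge a_jr/2$ after these moves. Moves belonging to one class have disjoint supports. Those belonging to later classes have total size less than $a_jr/4$. This gives the required estimate.

For the resulting surface, define
\[
Q=\{z\in S:\ \dd(z,\pi(F))\le br\},\qquad
Q_\alpha=\big(Q\cap B_r(x_\alpha)\big)\setminus\bigcup_{\beta<\alpha}B_r(x_\beta).
\]
The set $Q$ avoids all the shells. Therefore $Q_\alpha$ is compact and has distance at least $2br$ from $Q\setminus Q_\alpha$. The sets $Q_\alpha$ cover $Q\cap S_0$.

\smallskip
\emph{Step 2: producing parallel sheets.} Fix $\alpha$ with $Q_\alpha\ne\emptyset$, and let $\R^k$ be the spine of $\varphi_\alpha$. Tile it by closed cubes of side $c$. Let $A$ be the union of the cubes that come within distance $c$ of the $t$-coordinate of some point of $\pi^{-1}(Q_\alpha)$. Let $A^+$ be the $c$-neighborhood of $A$ in $\R^k$. The region
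\[
E_\alpha=\varphi_\alpha(A^+\times\{|w|\le2c\})
\]
projects into the $10cr$-neighborhood of $Q_\alpha$. In particular, these regions are disjoint for different $\alpha$.

By (T3), an arbitrarily small move in $E_\alpha$ makes $F$ equal to $T\times\{|w|\le s\}$ in $A\times\{|w|\le s\}$, for some $s>0$. Here $T$ is finite, and it is empty if $k\le1$. After a further small slide, $T$ avoids the boundaries of the cubes. Now expand radially in $w$, cutting the expansion off over $A^+\setminus A$. We obtain
\[
F\cap\varphi_\alpha(A\times\{|w|\le c\})=\varphi_\alpha(T\times\{|w|\le c\}).
\]
If $k=2$, then each square of $A$ times $\{|w|\le c/2\}$ is the box $\Box$ of an $\eps_1$-chart of radius $cr/2$. Apply Lemma~\ref{sheets} in each of these boxes. Their interiors are disjoint, so the moves do not affect one another's conclusions.

\smallskip
\emph{Step 3: conclusion.} The moves of Step 2 have total size at most $10cr<br$. So if the fiber over $z\in S_0$ meets the final surface, then $z\in Q$, and hence $z\in Q_\alpha$ for some $\alpha$. The fiber then lies in $\varphi_\alpha(A\times\{|w|\le\eps\})$.

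If $k\le1$, this set does not meet the surface. So $k=2$, and the fiber meets the surface in one of the boxes. By Lemma~\ref{sheets}, its diameter is less than $\eta$. Finally, all moves together have size at most $r<\tau$, and they are supported over $B_3(p)$.
\end{proof}

\subsection{Shrinking the resolution}

\begin{proof}[Proof of Theorem~\ref{local}]
Take a $\delta$-configuration with $\delta$ small. Let $\mathcal R$ be the uniform closure of the set of maps $\pi_0H$, where $H$ is a homeomorphism of $N$ supported in the compact set $\pi_0^{-1}(\bar B_5(p))$. This is a complete metric space, and by (T4) its elements are resolutions of $O$.

For a closed locally flat surface $F\subset N$ and $\eta>0$, let $\mathcal R(F,\eta)$ consist of those $\pi\in\mathcal R$ for which every fiber over $S_0$ that meets $F$ has diameter less than $\eta$. This set is open, because a Hausdorff limit of fibers of $\pi_j\to\pi$ lies in a fiber of $\pi$. It is dense by Proposition~\ref{push}.

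The part of the $2$-skeleta of the lattices $2^{-m}\Z^4$ lying in $N$ is covered by countably many locally flat $2$-spheres $F_l\subset N$, namely boundaries of small $3$-cubes. By Baire's theorem, there is $\pi\in\bigcap_{l,n}\mathcal R(F_l,1/n)$. Every fiber of $\pi$ over $S_0$ that meets one of the skeleta is a point.

Restrict $\pi$ over $B_1(p)$, and use (T4) to make it a homeomorphism over $B_1(p)\setminus S$. Then (T5) shows that $B_1(p)$ is a manifold. This contradicts $p\in S$.
\end{proof}

\section{Orbifold structure}

We start with isolated singular points.

\begin{Lem}\label{cone}
Suppose that the link $L$ of $x$ is a manifold, and that $x$ has a null neighborhood $V$ such that $V\setminus\{x\}$ is a manifold. Then $x$ is the vertex of a neighborhood homeomorphic to $C(L)$.
\end{Lem}

\begin{proof}
Let $r_j=2^{-j}$. Every subsequence of $(X,r_j^{-1}\dd,x)$ subconverges to a tangent cone. By (R3), Propositions~\ref{tame} and~\ref{embed} apply away from its vertex.

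Hence, for large $j$, there are $Y_j\in\YY_v$ homeomorphic to $L$ and embeddings $\varphi_j:Y_j\times[1/8,8]\to X$ with the following properties. Their images contain $B_{6r_j}(x)\setminus B_{r_j/6}(x)$. After rescaling by $r_j^{-1}$, they preserve mutual distances and distances from the vertex up to errors tending to zero. The set
\[
W_j=\bar B_{r_j/2}(x)\cup\varphi_j(Y_j\times[1/4,1])
\]
is a compact neighborhood of $x$ bounded by $\varphi_j(Y_j\times\{1\})$.

We claim that $W_j\setminus\operatorname{int}W_{j+1}\cong L\times[0,1]$ for large $j$. It suffices to prove this along a subsequence on which $Y_j\to Y$ and $Y_{j+1}\to Y'$. By (R2), we may reparametrize so that $Y_j=Y$ and $Y_{j+1}=Y'$.

On $Y'\times[1/2,2]$, the maps $\varphi_j^{-1}\varphi_{j+1}$ subconverge uniformly to a map which halves mutual distances and distances from the vertex. This map has the form $(z,t)\mapsto(\iota(z),t/2)$. Here $\iota$ is an isometric embedding between closed connected $3$-manifolds, and hence a homeomorphism. By (T2), $\partial W_{j+1}$ is the image of $\varphi_j(Y\times\{1/2\})$ under a homeomorphism supported in $\varphi_j(Y\times(2/5,3/5))$. This proves the claim.

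Stacking these products identifies $W_j$ with the closed cone over $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Sufficiency follows from Lemma~\ref{null} and Theorem~\ref{local}.

Conversely, let $X$ be a manifold. It clearly has locally finite second homology. Small balls are orientable, so the tangent cones are orientable by the local stability of orientability (\cite[Theorem 1.16]{BBP24} and \cite[\S2.3]{DP25}). By (R2), each link $L$ is a spherical manifold. By Lemma~\ref{cone}, $C(L)$ is a manifold at its vertex. Hence $L$ is simply connected, and $L\cong\Sp^3$.
\end{proof}

Theorem~\ref{orb} follows from Lemma~\ref{null} and the next statement.

\begin{Thm}\label{orblocal}
Let $U$ be a bounded, locally null open subset of a space. Suppose that all links in $U$ are manifolds and that $\PP_I\cap U$ is finite. Then $\PP$ has no accumulation point in $U$, the set $U\setminus\PP$ is a manifold, and each point of $\PP\cap U$ has a neighborhood homeomorphic to its tangent cones.
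\end{Thm}

\begin{proof}
Let $\PP'$ be the set of accumulation points of $\PP$ in $U$. By Theorem~\ref{local}, $U\setminus(\PP\cup\PP')$ is a manifold. By Lemma~\ref{cone}, the points of $(\PP\cap U)\setminus\PP'$ have conical neighborhoods. It remains to show that $\PP'$ is empty.

Suppose not, and let $\delta_j\to0$. By Lemma~\ref{baire}, there are $p_j\in\PP'$ and $s_j\to0$ such that $B_r(x)$ is $\delta_j$-conical for all $x\in\PP'\cap B_{s_j}(p_j)$ and $r\le s_j$. We may assume that $B_{s_j}(p_j)\subseteq U$ is null and contains no point of $\PP_I$ other than possibly $p_j$. Choose $z_j\in\PP$ with $0<\dd(z_j,p_j)<s_j/10$.

We claim that $z_j\notin\PP'$ for large $j$. Otherwise, rescaling by $\dd(z_j,p_j)^{-1}$ gives a limit cone with two vertices. Its cross-section is a suspension, so it is simply connected. By (R2), it is homeomorphic to the link of $z_j$ for large $j$. That link is a spherical manifold other than $\Sp^3$, a contradiction.

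Let $x_j$ be a point of $\PP'$ nearest to $z_j$, and put $r_j=\dd(x_j,z_j)>0$. A subsequence of $(X,r_j^{-1}\dd,x_j)$ converges to a cone over a manifold. The points $z_j$ converge to a point at distance $1$ from the vertex, which is spherical by (R3).

The ball $B_{r_j/2}(z_j)$ is null and contains finitely many points of $\PP$, whose complement in the ball is a manifold. By Proposition~\ref{links}, the link of $z_j$ is a homology sphere for large $j$. The only spherical homology spheres are $\Sp^3$ and the Poincar\'e sphere. This contradicts $z_j\in\PP\setminus\PP_I$.
\end{proof}

\section{Topological stability}

The last two results rest on the fact that intersection numbers in the limit persist along the sequence.

\begin{Lem}\label{degree}
Let $X_i\to X$, where the $X_i$ are oriented manifolds. Let $V$ be a connected open set with compact closure in an oriented open manifold subset of $X$. For large $i$, there are open sets $V_i\subseteq X_i$ and proper maps $f_i:V_i\to V$ of degree $\pm1$ with $\sup\dd(f_i,\mathrm{id})\to0$. In particular, $f_i^*$ preserves the cup product form on $H^2_c(V;\Q)$ up to sign.
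\end{Lem}

\begin{proof}
Let $R$ be a neighborhood retraction in $Z$ onto the manifold subset. Let $V_i$ consist of the points of $X_i\cap R^{-1}(V)$ lying in a fixed small neighborhood of $\bar V$. For large $i$, the restriction $f_i$ of $R$ to $V_i$ is proper.

Compute its degree at a regular point of $V$. By (R1) and Proposition~\ref{embed}, the preimage of that point lies in the image of an embedding $\varphi_i$ of a Euclidean ball, and $f_i\varphi_i$ is close to the identity. So the degree is $\pm1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{limits}]
Suppose that $X$ contains $m$ disjoint essential sets. Shrink them to connected essential sets with disjoint compact closures in the original ones. By Lemma~\ref{degree}, $M_i$ contains $m$ disjoint essential sets for large $i$. Hence $m\le\sup_ib_2(M_i)$, and $X$ is locally null, both by Lemma~\ref{null}.

The links of $X$ are manifolds by \cite[Theorem 1.1]{BPS24}. The corollary now follows from Theorems~\ref{orblocal} and~\ref{main}.
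\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}]
Let $X_i\to X$ in the given class. The convergence is non-collapsed, since $X$ has Hausdorff dimension four \cite{DPG18}. Fix $x\in X$, and let $V$ be the complement of a closed coordinate ball around $x$. Then $H^2_c(V;\Q)=H^2(X;\Q)$.

By Lemma~\ref{degree}, for large $i$ the space $H^2(X_i;\Q)$ contains a non-degenerate subspace of dimension $b_2(X)$ whose classes are supported away from a fixed ball $B_\rho(x)$. In particular, $b_2(X_i)\ge b_2(X)$.

Pass to a subsequence along which equality holds. An essential subset of $X_i\cap B_\rho(x)$ would give a non-zero class orthogonal to that subspace, which is impossible. So $X_i\cap B_\rho(x)$ is null. The point $x$ is spherical by Theorem~\ref{main}, and hence the sequence is $4$-connected at $x$ by Proposition~\ref{tame}.

Since $x$ is arbitrary, Proposition~\ref{embed} with $A=X$ gives embeddings $X\to X_i$ for large $i$. An embedding between closed connected $4$-manifolds is a homeomorphism.
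\end{proof}

\begin{thebibliography}{BDVW01}

\bibitem[ABS19]{ABS19} G. Antonelli, E. Bru\`e, D. Semola, \emph{Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces}, Anal. Geom. Metr. Spaces 7 (2019).

\bibitem[AY26]{AY26} J. An, S. Yoon, \emph{Contractible 4-manifolds with nonnegative Ricci curvature and Euclidean volume growth}, arXiv:2611.32112.

\bibitem[BB11]{BB11} A. Bj\"orn, J. Bj\"orn, \emph{Nonlinear potential theory on metric spaces}, EMS, 2011.

\bibitem[BBP24]{BBP24} C. Brena, E. Bru\`e, A. Pigati, \emph{Lower Ricci curvature bounds and the orientability of spaces}, preprint, 2024.

\bibitem[BDVW01]{BDVW01} M. Bestvina, R. Daverman, G. Venema, J. Walsh, \emph{A 4-dimensional 1-LCC shrinking theorem}, Topology Appl. 110 (2001).

\bibitem[BNS22]{BNS22} E. Bru\`e, A. Naber, D. Semola, \emph{Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. 228 (2022).

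\bibitem[BPS24]{BPS24} E. Bru\`e, A. Pigati, D. Semola, \emph{Topological regularity and stability of noncollapsed spaces with Ricci curvature bounded below}, arXiv:2405.03839.

\bibitem[CC97]{CC97} J. Cheeger, T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem[CF79]{CF79} T. Chapman, S. Ferry, \emph{Approximating homotopy equivalences by homeomorphisms}, Amer. J. Math. 101 (1979).

\bibitem[D86]{D86} R. Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

\bibitem[DP25]{DP25} Q. Deng, A. Pigati, \emph{Topology of non-collapsed three-dimensional RCD spaces}, arXiv preprint, December 2025.

\bibitem[DPG18]{DPG18} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem[DV09]{DV09} R. Daverman, G. Venema, \emph{Embeddings in manifolds}, AMS, 2009.

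\bibitem[EK71]{EK71} R. Edwards, R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

\bibitem[FQ90]{FQ90} M. Freedman, F. Quinn, \emph{Topology of 4-manifolds}, Princeton Univ. Press, 1990.

\bibitem[FW91]{FW91} S. Ferry, S. Weinberger, \emph{Curvature, tangentiality, and controlled topology}, Invent. Math. 105 (1991).

\bibitem[HH25]{HH25} H. Huang, X.-T. Huang, \emph{Nonnegative Ricci curvature, Euclidean volume growth, and the fundamental groups of open 4-manifolds}, arXiv:2502.03259.

\bibitem[J14]{J14} R. Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).

\bibitem[KM21]{KM21} V. Kapovitch, A. Mondino, \emph{On the topology and the boundary of $N$-dimensional $\RCD(K,N)$ spaces}, Geom. Topol. 25 (2021).

\bibitem[M00]{M00} X. Menguy, \emph{Noncollapsing examples with positive Ricci curvature and infinite topological type}, Geom. Funct. Anal. 10 (2000).

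\bibitem[P93]{P93} G. Perelman, \emph{Elements of Morse theory on Aleksandrov spaces}, Algebra i Analiz 5 (1993).

\bibitem[P94]{P94} G. Perelman, \emph{Manifolds of positive Ricci curvature with almost maximal volume}, J. Amer. Math. Soc. 7 (1994).

\bibitem[P97]{P97} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison geometry, MSRI Publ. 30, 1997.

\bibitem[Pet90]{Pet90} P. Petersen, \emph{A finiteness theorem for metric spaces}, J. Differential Geom. 31 (1990).

\bibitem[Q82]{Q82} F. Quinn, \emph{Ends of maps. III: Dimensions 4 and 5}, J. Differential Geom. 17 (1982).

\bibitem[Q87]{Q87} F. Quinn, \emph{An obstruction to the resolution of homology manifolds}, Michigan Math. J. 34 (1987).

\bibitem[S14]{S14} G. Savar\'e, \emph{Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. 34 (2014).

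\end{thebibliography}

\end{document}
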